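# Landing Theorems for Entire Functions with Unbounded Singular Orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every periodic dynamic ray of a transcendental entire function with finitely many singular values lands, whatever the behavior of the singular orbits. We also prove the converse for a class of functions containing all exponential and cosine maps: if no singular value escapes, then every repelling or parabolic periodic point is the landing point of a periodic ray. For exponential maps this settles a conjecture of Rempe.

## 1. Introduction

The Douady–Hubbard landing theorem for a polynomial without escaping critical points has two halves. Periodic rays land at repelling or parabolic points, and each such point is the landing point of a periodic ray [M, Theorems 18.10 and 18.11]. A nonescaping orbit of a polynomial is bounded. A nonescaping singular orbit of a transcendental entire function may be dense in the plane, and then the hyperbolic metric used in the classical proofs is not available.

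Let $f$ be a transcendental entire function. A *periodic ray* of $f$ is a continuous injective curve $\gamma:\mathbb R\to\mathbb C$ such that $\gamma(t)\to\infty$ as $t\to+\infty$ and, for some $p\ge1$,
$$f^p(\gamma(t))=\gamma(t+1)\qquad\text{for all }t.$$
The ray *lands* if $\gamma(t)$ has a finite limit as $t\to-\infty$.

Rempe [R1] showed that all periodic rays of $E_\kappa(z)=e^z+\kappa$ land if $\kappa$ does not escape. His proof depends on the parameter space being one-dimensional. The problem has remained open for other families, including the cosine maps $ae^z+be^{-z}$; see [BR, final section] and [BF2, Introduction]. We solve it for all functions of finite type.

**Theorem 1.** *Let $f$ be a transcendental entire function with finitely many singular values. Then every periodic ray of $f$ lands at a repelling or parabolic periodic point.*

*Remark.* Nothing is assumed about the growth of $f$ or about its singular orbits. If no singular value escapes, then a periodic curve given only for large $t$ extends to a periodic ray by pulling back, so Theorem 1 contains [R1, Theorem 1]. The proof also allows a bounded infinite set of singular values, provided that all but finitely many lie in a closed forward invariant set disjoint from the ray.

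In the converse direction, [R1, Theorem 2] shows that at most one cycle of a nonescaping exponential map receives no periodic ray. It is conjectured there that this cycle is never repelling. We prove this in a more general setting. Call a singular value *tame* if it is not an asymptotic value and the local degrees of $f$ at its preimages are bounded.

**Theorem 2.** *Let $f$ be a transcendental entire function of finite order with finitely many singular values, none of which escapes. Suppose that*

1. *among the singular values with unbounded orbit, at most one is not tame;*
2. *there are $C_0\ge1$ and $0\le\beta<1$ such that $\rho\le C_0(1+|\xi|)^\beta$ whenever $f$ is injective on the disk $D(\xi,\rho)$.*

*Then every repelling or parabolic periodic point of $f$ is the landing point of a periodic ray.*

Both conditions hold throughout the most studied families.

**Corollary 1.** *Let $f$ be a transcendental function of the form $\sum_{k=-m}^m a_ke^{kz}$, or of the form $Pe^Q+c$ with polynomials $P$ and $Q$. Suppose that no singular value of $f$ escapes. Then all periodic rays land, and their landing points are exactly the repelling and parabolic periodic points.*

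In exponential parameter space, this means that hyperbolic components have no "ghost limbs". We use the terminology of [R1, Section 4].

**Corollary 2.** *Let $W$ be a hyperbolic component of the exponential family. Every nonescaping parameter in the wake of $W$ belongs to $\overline W$ or to a subwake of $W$.*

Apart from [R1], earlier landing theorems restrict the postsingular set. Periodic rays are known to land when they avoid its closure [R2, Appendix B]; see also [D]. The converse was proved for several classes of exponential maps by Schleicher and Zimmer [SZ], and for geometrically finite maps by Mihaljević-Brandt [MB]. For bounded postsingular sets it is due to Benini and Lyubich [BL] in the exponential family and to Benini and Rempe [BR] in general. Assuming that periodic rays land, Benini and Fagella proved a separation theorem [BF1] and bounded the number of repelling cycles that receive no periodic ray [BF2]. Theorem 1 verifies this assumption for maps of finite type without escaping singular values.

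The proof of Theorem 1 is topological. When a neighborhood of a point of the ray is pulled back along the ray, a singular value may obstruct the pullback. We show that each singular value can do so only once.

For Theorem 2 we follow the outline of [BL] and [BR], which is to pull a ray back towards the periodic point and pass to limits. Hyperbolic contraction is replaced by two observations. An unbounded nonescaping orbit provides large radii $R$ at which $(\log R)^3$ successive pullbacks can be controlled. An area estimate, in the spirit of the Pommerenke–Levin–Yoccoz inequality, then shows that this finite number of steps suffices.

**Organization of the article.** Section 2 collects known facts about rays. Section 3, which is independent of it, proves Theorem 1. Section 4 contains the pullback estimates, Section 5 proves Theorem 2, and Section 6 derives the corollaries.

**Notation and preliminaries.** We write $D_r=D(0,r)$. The singular set of $f$ is $S(f)$ and its escaping set is $I(f)$. If $S(f)$ is bounded, then $S(f^m)\subset\bigcup_{j<m}f^j(S(f))$. If $S(f)$ is finite, then $f$ has neither wandering domains nor Baker domains [EL]. Since periodic points are dense in the Julia set, points with bounded orbit are then dense in $\mathbb C$. Proofs end with ■ and quoted results with □.

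## 2. Ray Tails and External Addresses

In this section $f$ has finite order, $S(f)$ is finite, and $S(f)\cap I(f)=\emptyset$.

Fix $r_0>1$ with $S(f)\cup\{f(0)\}\subset D_{r_0}$. The components of $\{|f|>r_0\}$ are the *tracts* of $f$. Choose an arc $\delta$ from $\partial D_{r_0}$ to $\infty$ that avoids $D_{r_0}$ and the closures of the tracts. The components of $f^{-1}(\mathbb C\setminus(\overline{D_{r_0}}\cup\delta))$ are the *fundamental domains*, and only finitely many of them meet any compact set [BR, Section 2]. For $r>r_0$, put
$$J_r=\{z:|f^n(z)|\ge r\text{ for all }n\ge0\}.$$
The *address* of $z\in J_r$ is the sequence of fundamental domains visited by its orbit. It depends continuously on $z$, so it is constant on connected subsets of $J_r$. The shift on addresses is denoted by $\sigma$.

A *tail* is a curve $\tau:[0,\infty)\to I(f)$ such that each $f^n\circ\tau$, $n\ge0$, is injective and tends to $\infty$, and $f^n\to\infty$ uniformly on $\tau$. For every $r$, a tail has a terminal subarc in $J_r$. This defines the address of the tail.

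**Proposition 1** ([RRRS]). *There are $r_1>r_0$ and $K>1$ with the following properties.*

(a) *Every escaping point has an iterate that lies on a tail.*

(b) *Every closed, connected, unbounded subset of $J_{r_1}$ is an arc to $\infty$, and its proper terminal subarcs are tails. Two such arcs with the same address are nested.*

(c) *If $w$ precedes $z$ on such an arc, then $|w|\le|z|^K$.*

(d) *On each such arc there is a continuous argument with $|\arg z|\le K\log|z|$.* □

These facts are proved in logarithmic coordinates in [RRRS, Sections 4 and 5]. Item (d) is the bounded slope of the tracts. Items (a)–(c) come from the uniform linear head-start condition and the associated speed ordering.

A tail avoids the finite set $S(f^m)$. Hence it has a unique lift under $f^m$ starting at any given preimage of its initial point, and this lift is a tail. It follows that *every escaping point is the initial point of a tail*, and that *any two tails with the same address are nested*.

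## 3. Landing of Periodic Rays

Let $S(f)$ be bounded and let $\gamma$ be a periodic ray. Suppose that $P$ is a closed set such that $f(P)\subset P$, $P\cap\gamma=\emptyset$, and $S(f)\setminus P$ is finite. For Theorem 1, take $P=\emptyset$.

These assumptions pass to iterates, so we may suppose that $f(\gamma(t))=\gamma(t+1)$. After translating the parameter, we may also suppose that
$$\gamma(t)\notin S(f)\qquad\text{for }t\le2.\tag{1}$$

**Theorem 3.** *For each $t_0\le0$, the point $\gamma(t_0)$ has a neighborhood on which, for every $n$, there is a branch of $f^{-n}$ taking $\gamma(t_0)$ to $\gamma(t_0-n)$.*

*Proof.* We may take $t_0=0$. Put $x_n=\gamma(-n)$. By the Schoenflies theorem, there is a homeomorphism $\Theta$ of $\mathbb C$ with $\Theta(t)=\gamma(t)$ for $t\ge-2$. Write $B(\rho)=\Theta(D_\rho)$, and choose $\rho_0<1$ such that $B(\rho_0)$ is disjoint from $P$ and from $f(B(\rho_0))$.

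By (1), there is a germ $h_n$ of $f^{-n}$ with $h_n(x_0)=x_n$. Let $\rho_n\in(0,\rho_0]$ be maximal such that $h_n$ extends to $B(\rho_n)$, and set $U_n=h_n(B(\rho_n))$. Then $\rho_{n+1}\le\rho_n$ and $f(U_{n+1})\subset U_n$. We show that $\rho_{n+1}<\rho_n$ happens only finitely often.

*The obstruction.* Suppose that $n\ge1$ and $\rho_{n+1}<\rho_n$. Then there is $y\in\partial B(\rho_{n+1})$ near which $h_{n+1}$ has no holomorphic extension. Let $e$ be the $\Theta$-image of the segment $[0,\Theta^{-1}(y)]$, and put
$$v=h_n(y),\qquad c=h_n(e),\qquad c^*=c\setminus\{x_n\},\qquad \tilde c=h_{n+1}(e\setminus\{y\}).$$
The limit set of $\tilde c$ at its open end is a connected subset of $f^{-1}(v)\cup\{\infty\}$, and hence a single point $\omega$. By the choice of $y$, either $\omega=\infty$ or $\omega$ is a critical point. Thus $v\in S(f)$. Also $v\notin P$, since $f^n(v)=y\notin P$.

If $\Theta^{-1}(y)$ were real, uniqueness of lifts would give $v\in\gamma((-\infty,1))$, contrary to (1). So $e$ meets $\gamma([-2,\infty))$ only in $x_0$. Applying the appropriate iterate of $f$, we obtain:

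- (i) $c$ and $\tilde c$ meet $\gamma([-n-2,\infty))$ only in $x_n$ and $x_{n+1}$, respectively;
- (ii) $f(c^*)$ and all $U_m$ with $m>n$ are disjoint from $\gamma([-n,\infty))$;
- (iii) $f(c)$ and $U_{n+1}$ are disjoint from $c$.

In particular, $\ell=c\cup\gamma([-n,\infty))$ is an arc from $v$ to $\infty$. We claim that
$$U_m\cap\ell=\emptyset\qquad\text{for all }m>n.\tag{2}$$
The singular value obtained from a later decrease $\rho_{m+1}<\rho_m$ lies in $U_m$, so by (2) it differs from $v$. As $S(f)\setminus P$ is finite, the theorem follows from (2).

*A separating curve.* There is a set $\Lambda$ such that $\Lambda\cup\{\infty\}$ is a Jordan curve and
$$\tilde c\cup\gamma([-n-1,\infty))\subset\Lambda\subset f^{-1}(\ell).$$
If $\omega=\infty$, the set on the left will do. If $\omega$ is a critical point, add a second, maximal lift of $\ell$ starting at $\omega$, continued arbitrarily through any further critical points. This lift tends to $\infty$. It does not meet the first lift again, because $f^{-1}(\ell)$ contains no Jordan curve. Indeed, the interior of such a curve would be mapped onto a bounded open set with boundary in the arc $\ell$, which is impossible.

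By (ii) and (iii), $f(c^*)\cap\ell=\emptyset$, so $c^*\cap\Lambda=\emptyset$. Orient $\gamma$ towards $\infty$. Near $x_{n+1}$, the map $f$ is an orientation-preserving homeomorphism that preserves the direction of $\gamma$ and takes $\tilde c$ to $c$. Hence $c$ and $\tilde c$ leave the arc $\gamma([-n-2,\infty))$ on the same side, say the left.

Traverse $\Lambda$ so as to arrive at $x_{n+1}$ along $\tilde c$ and continue along $\gamma$. Then $c^*$ lies to the left of $\Lambda$, while the points $\gamma(t)$ with $t$ slightly less than $-n-1$ lie to the right. So $\Lambda$ separates these points from $c^*$.

*Proof of (2).* For $k>n$, let
$$G_k=\gamma([-k,-n))\cup U_{n+1}\cup\dots\cup U_k.$$
By (i)–(iii), $G_{n+1}\cap\ell=\emptyset$. Suppose that $G_k\cap\ell=\emptyset$, and consider the connected set
$$G'=\gamma([-k-1,-n-1))\cup U_{n+2}\cup\dots\cup U_{k+1}.$$
Since $f(G')\subset G_k$, the set $G'$ avoids $\Lambda$. It therefore lies to the right of $\Lambda$ and avoids $c$. It also avoids $\gamma([-n,\infty))$, by (ii) and the injectivity of $\gamma$. Hence $G_{k+1}=G_{n+1}\cup G'$ avoids $\ell$, and (2) follows by induction. ■

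*Proof of Theorem 1.* With Theorem 3 in hand, the argument is classical; compare [R2, Appendix B]. Let $t_0\in[-1,0]$, and let $h_n$ be the branches from Theorem 3, defined on a small disk $B$ around $\gamma(t_0)$. We may assume that $B$ avoids two given cycles. The $h_n$ then omit these cycles and form a normal family.

Every limit function is constant. Otherwise $h_{n_k}\to h$ with $h$ nonconstant, and there is a neighborhood $V$ of $h(\gamma(t_0))$ with $f^{n_k}(V)\subset B$ for all large $k$. This is impossible, because $V$ contains points of $\gamma$, and these escape.

By compactness of $[-1,0]$, the spherical diameter of $\gamma([-n-1,-n])$ tends to zero. So every finite accumulation point of $\gamma(t)$ as $t\to-\infty$ is fixed by $f$. The accumulation set in the sphere is connected, and is therefore a single fixed point or $\infty$.

Suppose it is $\infty$. By [EL, Lemma 1], there is $R$ with $S(f)\cup\{f(0)\}\subset D_R$ such that $|zf'(z)/f(z)|\ge2$ whenever $|f(z)|>R$. Choose $T$ with $|\gamma(t)|>R$ for $t\le T$, and let $\zeta$ be a continuous logarithm of $\gamma$ on $(-\infty,T]$. On the half-plane $\{\operatorname{Re}w>\log R\}$ there is a holomorphic map $\varphi$ with $f(e^{\varphi(w)})=e^w$ and $\varphi(\zeta(t))=\zeta(t-1)$. It satisfies $|\varphi'|\le1/2$. Hence $\zeta(T-n)$ is a Cauchy sequence, a contradiction.

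So $\gamma$ lands at a fixed point. This point is repelling or parabolic by the Snail Lemma [M, Lemma 16.2]. ■

## 4. Pullbacks at a Good Radius

In this section and the next, $f$ satisfies the hypotheses of Theorem 2. The letter $C$ denotes constants that may change from line to line but never depend on the large radius $R$. Put
$$N=\lceil(\log R)^3\rceil,\qquad X_n=\{z:|f^j(z)|<R\text{ for }0\le j<n,\ |f^{n+1}(z)|>R\}\quad(n\ge0).$$
Thus $X_0=\{|f|>R\}$ and $X_{n+1}=D_R\cap f^{-1}(X_n)$. If $m\ge n+2$, then $X_m\cap X_n=\emptyset$. So *each point belongs to at most two of the sets $X_n$*.

Call $R$ *good* if every singular value in $\bigcup_nX_n$ is tame.

**Proposition 2.** *There are arbitrarily large good radii.*

*Proof.* For large $R$, singular values with bounded orbit belong to no $X_n$. By hypothesis 1, it remains to consider a single singular value $v$, whose orbit $v_j=f^j(v)$ is unbounded and does not tend to $\infty$.

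Call $m$ a record if $|v_m|=\max_{j\le m}|v_j|$. There are infinitely many records and infinitely many non-records. So there are arbitrarily large records $m$ for which $m+1$ is not a record. For such an $m$, take $R=|v_m|$. If $v\in X_n$, then $|v_{n+1}|>R$ forces $n>m$. But then $|v_m|<R$, a contradiction. ■

We use hypothesis 2 in the following form. If $M,r\ge1$, the map $f$ is injective on $D(\xi,\rho)$, and $D(\xi,M\rho)$ meets $D_r$, then
$$M\rho\le(3C_0M)^{1/(1-\beta)}\,r^\beta.\tag{3}$$
This follows from $M\rho\le C_0M(1+r+M\rho)^\beta$ by treating the cases $M\rho\le r$ and $M\rho>r$ separately.

**Proposition 3.** *Let $0<a<b\le1$, let $V\subset\mathbb C$ be a simply connected domain, and let $g:V\to D_b$ be a proper holomorphic map of degree at most $\nu$. For each component $U$ of $g^{-1}(D_a)$, there is a disk $D(\xi,\rho)\subset V$ on which $g$ is injective and such that*
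$$U\subset D\Bigl(\xi,\frac{16\pi\nu^2}{b-a}\,\rho\Bigr).$$

*Proof.* Put $\varepsilon=(b-a)/(2\nu)$. As $g$ has at most $\nu-1$ critical values, there is $u\in[a+\varepsilon,b-\varepsilon]$ such that none of them has modulus in $(u-\varepsilon,u+\varepsilon)$. The component $U'\supset U$ of $g^{-1}(D_u)$ is a bounded Jordan domain. Let $\xi$ minimize $|g'|$ on $\partial U'$. Then $\partial U'$ has length at most $2\pi\nu/|g'(\xi)|$. By Koebe's theorem, applied to the inverse branch on $D(g(\xi),\varepsilon)$, we may take $\rho=\varepsilon/(4|g'(\xi)|)$. ■

The proof of the next estimate uses shrinking neighborhoods, a device due to Przytycki [P].

**Proposition 4.** *For every $A>0$ there is $C_1\ge1$ such that the following holds for all sufficiently large good $R$. Let $1\le n\le N$, and let $E$ be a connected set such that*

- *$f^n(E)$ lies in a component $T$ of $X_0$ and has hyperbolic diameter at most $A$ in $T$;*
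- *each of $E,f(E),\dots,f^{n-1}(E)$ meets $D_{R/2}$.*

*Then there is a disk $D(\xi,\rho)\subset X_n$ on which $f$ is injective and such that $E\subset D(\xi,C_1\rho)$. In particular, $\operatorname{diam}E\le CR^\beta$.*

*Proof.* The domain $T$ is simply connected. Choose a Riemann map $\phi:T\to D_1$ with $\phi(f^n(E))\subset D_a$, where $a<1$ depends only on $A$. Let $q=\#S(f)$, and let $d\ge1$ bound the local degrees over tame singular values. The set
$$\mathcal E=\{j:X_j\cap S(f)\ne\emptyset\}$$
has at most $2q$ elements, and $0\notin\mathcal E$ for large $R$. Put $\theta=(1-a)/(2q+3)$ and $a_0=1-\theta$, and define
$$a_j=\begin{cases}a_{j-1}-\theta&\text{if }j\in\mathcal E,\\ a_{j-1}-\theta/N&\text{otherwise.}\end{cases}$$
Then $a_n\ge a+\theta$. For $0\le j\le n$, let $U_j$ be the component of $f^{-j}(\phi^{-1}(D_{a_j}))$ that contains $f^{n-j}(E)$. We prove by induction:

> $U_j$ is simply connected, lies in $X_j$, and contains at most one singular value. The map $\phi\circ f^j:U_j\to D_{a_j}$ is proper, of degree at most $d^{\#(\mathcal E\cap[0,j))}$.

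This is clear for $j=0$. Assume it for $j-1$, and let $V\supset U_j$ be the corresponding component of $f^{-1}(U_{j-1})$. If $U_{j-1}$ contains no singular value, then $f:V\to U_{j-1}$ is conformal. Otherwise $j-1\in\mathcal E$, and the unique singular value in $U_{j-1}$ is tame because $R$ is good. By the classification of coverings of a punctured disk, $V$ is then simply connected and $f:V\to U_{j-1}$ is proper of degree at most $d$. This gives the degree bound, and $U_j$ is simply connected by the maximum principle.

Proposition 3, with $\nu=d^{2q}$, yields a disk $D(\xi,\rho)\subset V$ on which $f$ is injective, with
$$U_j\subset D(\xi,M\rho),\qquad M=\frac{16\pi\nu^2}{a_{j-1}-a_j}\le CN.$$
Since $U_j$ meets $D_{R/2}$, inequality (3) gives $M\rho<R/4$ for large $R$. Hence $U_j\subset D_R$, and so $U_j\subset X_j$.

Suppose that $U_j$ contains two singular values. Then $j\in\mathcal E$, so $M$ does not depend on $R$. It follows that $\rho$ is bounded below and, by (3) with $r=r_0$, that $|\xi|$ is bounded above, both independently of $R$. Points with bounded orbit are dense, so a fixed finite set of them meets every such disk $D(\xi,\rho)$. But $|f^{j+1}|>R$ on $V$. This is a contradiction for large $R$, and the induction is complete.

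Now apply Proposition 3 to $\phi\circ f^n:U_n\to D_{a_n}$ and the smaller disk $D_a$. As $a_n-a\ge\theta$, we obtain the required disk, with $C_1=16\pi\nu^2/\theta$. The diameter bound follows from $|\xi|<R$ and hypothesis 2. ■

## 5. Proof of Theorem 2

Let $z_0$ be a repelling or parabolic periodic point. Choose $p$ such that $f^p$ fixes $z_0$, with multiplier $1$ in the parabolic case. Let $\psi$ be the local inverse of $f^p$ at $z_0$.

Let $\Delta'$ be a small disk around $z_0$ in the repelling case. In the parabolic case, let it be a union of small repelling petals, one for each repelling direction, with $\overline{\psi(\Delta')}\subset\Delta'\cup\{z_0\}$. Put $\Delta=\Delta'\cap I(f)$. Then $\psi(\Delta)\subset\Delta$, and $\psi^j\to z_0$ uniformly on $\Delta$. Points of attracting petals do not escape, so $\Delta$ contains all escaping points near $z_0$. By compactness, there is $\varepsilon\in(0,1)$ such that
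$$z\in I(f),\quad\operatorname{dist}(z,\psi(\Delta))<\varepsilon\quad\Longrightarrow\quad z\in\Delta.\tag{4}$$

### A backward orbit of tails

Eremenko's construction [E, proof of Theorem 1] gives an escaping point $x$ with
$$\frac{\log|f^{j+1}(x)|}{\log|f^j(x)|}\to\infty.\tag{5}$$
This property is shared by the grand orbit of $x$, which accumulates at every point of the Julia set. So we may assume that $x\in\Delta$.

Let $\Gamma_0$ be a tail starting at $x$. Taking images and lifts, we obtain tails $\Gamma_k:[0,\infty)\to I(f)$, $k\in\mathbb Z$, with
$$f\circ\Gamma_{k+1}=\Gamma_k,\qquad\Gamma_{jp}(0)=\psi^j(x)\quad(j\ge0).$$
If $k\ge0$ is a multiple of $p$, uniqueness of lifts shows that
$$\Gamma_k([0,t])\subset\Delta\quad\Longrightarrow\quad\Gamma_{k+p}=\psi\circ\Gamma_k\text{ on }[0,t].\tag{6}$$

Given a large good radius $R$, define
$$t_k=\min\{t\ge0:\Gamma_k([t,\infty))\subset J_{R^2}\}.$$
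Then $t_{k-1}\le t_k$, and $|\Gamma_k(t_k)|=R^2$ whenever $t_{k-1}<t_k$. For large $R$, the inequality $|f(z)|\ge R^2$ implies $|z|\ge r_1$. Hence $\Gamma_k([t_{k-1},\infty))\subset J_{r_1}$.

For large $R$ we also have
$$t_k=0\ \text{ if }k\le-\log R,\qquad\quad|\Gamma_k(0)|<R^{1/2}\ \text{ if }k\le0\text{ and }t_{k-1}>0.\tag{7}$$
To see this, use (5) to choose $j_0$ such that $\Gamma_{-j}\subset J_{r_1}$ and $|f^{j+1}(x)|\ge|f^j(x)|^{4K}$ for $j\ge j_0$. Suppose that $|f^j(x)|\ge R^{1/2}$. For large $R$ this forces $j\ge j_0$, so all later iterates of $x$ have modulus at least $R^{2K}$. By Proposition 1(c), $t_{-j-1}=0$. This proves the second claim. The first follows because $|f^j(x)|\ge R^{1/2}$ for some $j=O(\log\log R)$.

**Proposition 5.** *There is $A>0$, independent of $R$ and $k$, with the following property. If $t_{k-1}<t_k$, then $[t_{k-1},t_k]$ can be cut into at most $C\log R$ closed intervals whose images under $\Gamma_k$ have hyperbolic diameter at most $A$ in a component of $X_0$.*

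*Proof.* Let $T$ be the component of $X_0$ containing $\Gamma_k([t_{k-1},t_k])$. Put $\zeta(t)=\log\Gamma_{k-1}(t)$, with the argument from Proposition 1(d), and $u=\operatorname{Re}\zeta$. A branch of $\log f$ maps $T$ conformally onto $H=\{\operatorname{Re}w>\log R\}$ and takes $\Gamma_k(t)$ to $\zeta(t)$.

By Proposition 1(c), $|\Gamma_k|\le R^{2K}$ on $[t_{k-1},t_k]$. Since $f$ has finite order, $2\log R\le u\le R^C$ there. Cut the interval at the first times at which $u$ reaches $2^iu(t_{k-1})$, for $i=1,2,\dots$. This gives at most $C\log R$ intervals.

If $b$ is the initial value of $u$ on one of them, then Proposition 1(c) and (d) show that, throughout that interval,
$$\frac b{2K}\le\frac u2\le u-\log R\le2b,\qquad|\operatorname{Im}\zeta|\le2Kb.$$
This bounds the hyperbolic diameter in $H$ in terms of $K$. ■

Fix these subdivisions. A *piece of level $l$* of $\Gamma_k$ is the image under $\Gamma_k$ of one of the intervals subdividing $[t_{k-l-1},t_{k-l}]$. For $l\ge1$, the map $f$ takes it to a piece of level $l-1$ of $\Gamma_{k-1}$.

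### Trapping the tails

**Proposition 6.** *For every sufficiently large good $R$, there is $n\ge1$ such that:*

$(\mathrm B_k)$ *if $k\in\mathbb Z$ and $t_{k-1}>0$, then $\Gamma_k([0,t_{k-1}])\subset D_{R/2}$;*

$(\mathrm T_k)$ *if $k\ge0$ is a multiple of $p$, then $\Gamma_k([0,t_{k-n}])\subset\Delta$.*

*Proof.* Let $C_1$ be given by Proposition 4 for the constant $A$ of Proposition 5. By (3), there is $L$, independent of $R$, with the following property: if $f$ is injective on $D(\xi,\rho)$ and $D(\xi,C_1\rho)$ comes within distance $1$ of $\Delta$, then $D(\xi,\rho)\subset D_L$.

The areas of the sets $X_l\cap D_L$ sum to at most $2\pi L^2$. So there is $n$ with $N/2\le n\le N-p$ such that
$$\operatorname{area}(X_l\cap D_L)\le C/N\qquad\text{for }n\le l<n+p.\tag{8}$$

We argue by induction on $k$. Both statements are vacuous for $k\le-\log R$, by (7). Suppose that they hold for all indices less than $k$.

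Let $E$ be a piece of $\Gamma_k$ of level $l$, where $1\le l<n+p$. By $(\mathrm B_{k-1}),\dots,(\mathrm B_{k-l+1})$, the sets $f(E),\dots,f^{l-1}(E)$ lie in $D_{R/2}$. So Proposition 4 applies as soon as $E$ meets $D_{R/2}$. Together with (8), it gives
$$\operatorname{diam}E\le CR^\beta\qquad\text{if }E\cap D_{R/2}\ne\emptyset,\tag{9}$$
$$\operatorname{diam}E\le CN^{-1/2}\qquad\text{if }l\ge n\text{ and }\operatorname{dist}(E,\Delta)<1.\tag{10}$$
The constants are independent of $k$.

*Proof of $(\mathrm B_k)$.* Suppose that $t_{k-1}>0$. We first check that
$$\Gamma_k([0,t_{k-n-p}])\subset D_{R/4}.$$
For $k\le0$ this follows from (7). For $k>0$, let $j$ be the largest multiple of $p$ less than $k$. Then $t_{k-n-p}\le t_{j-n}$. By $(\mathrm T_j)$ and (6), the arc in question lies in $\bigcup_{0\le i<p}f^i(\psi(\Delta))$, a bounded set independent of $R$.

The rest of $\Gamma_k([0,t_{k-1}])$ consists of at most $CN\log R$ pieces, of levels between $1$ and $n+p-1$. Apply (9) to them one after another, in order of increasing parameter. For large $R$ we have $CN(\log R)R^\beta<R/4$, so the curve never leaves $D_{R/2}$.

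*Proof of $(\mathrm T_k)$.* For $k=0$, we have $t_{-n}=0$ and $\Gamma_0(0)=x\in\Delta$. For a positive multiple $k$ of $p$, statement $(\mathrm T_{k-p})$ and (6) give
$$\Gamma_k([0,t_{k-n-p}])\subset\psi(\Delta).$$
The rest of $\Gamma_k([0,t_{k-n}])$ consists of at most $C\log R$ pieces, of levels between $n$ and $n+p-1$. Apply (10) to them one after another. For large $R$ we have $C(\log R)N^{-1/2}<\varepsilon$, so they all lie in $\Delta$ by (4). ■

### Passing to the limit

Fix $R$ and $n$ as in Proposition 6, with $R$ so large that $t_0>0$. For $k\ge1$, the tails
$$\tau_k=\Gamma_k([t_k,\infty))\subset J_{R^2},\qquad\tau_k'=\Gamma_k([t_{k-1},\infty))\subset J_{r_1}$$
start on $\partial D_{R^2}$ and in $D_{R/2}$, respectively.

Let $\underline s^k$ be the address of $\Gamma_k$. Then $\sigma(\underline s^{k+1})=\underline s^k$, and the first $k$ entries of $\underline s^k$ are among the finitely many fundamental domains that meet $D_{R/2}$. Hence the set $\mathcal A$ of limit points of the sequence $(\underline s^{jp})_{j\ge0}$ is nonempty and compact, and $\sigma^p(\mathcal A)=\mathcal A$.

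**Proposition 7.** *For each $\underline s\in\mathcal A$, the union $g_{\underline s}$ of all tails with address $\underline s$ is an open arc from $z_0$ to $\infty$.*

*Proof.* Choose multiples $k_i\to\infty$ of $p$ with $\underline s^{k_i}\to\underline s$. For $j\ge0$, put $m_j=n+jp$ and
$$\eta_{i,j}=\Gamma_{k_i}([t_{k_i-m_j},\infty)).$$
By $(\mathrm T_{k_i-jp})$ and (6), we have $\Gamma_{k_i}([0,t_{k_i-m_j}])\subset\psi^j(\Delta)$ for large $i$.

We take Hausdorff limits on the sphere and then delete $\infty$. After passing to a diagonal subsequence, $\eta_{i,j}$ converges to a closed set $\eta_j$ for each $j$. These sets increase with $j$, and
$$\eta_j\cap\overline{\psi^j(\Delta)}\ne\emptyset,\qquad\eta_l\setminus\eta_j\subset\overline{\psi^j(\Delta)}\quad(l>j).\tag{11}$$
We claim that each $\eta_j$ is a tail with address $\underline s$. Fix $j$ and write $m=m_j$, so that $f^m(\eta_{i,j})=\tau_{k_i-m}$.

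Along a further subsequence, $\tau_{k_i-m}\to\tau$ and $\tau'_{k_i-m}\to\tau'$. These limits are nonempty closed subsets of $J_{r_1}$, all of whose points have address $\sigma^m(\underline s)$. Each becomes a continuum when $\infty$ is added, so all their components are unbounded. By Proposition 1(b), both are arcs to $\infty$. Moreover $\tau\subsetneq\tau'$, since $\tau\subset J_{R^2}$ while $\tau'$ meets $\overline{D_{R/2}}$. Thus $\tau$ is a tail, and in particular it avoids $S(f^m)$.

Choose a continuum $Y\subset\mathbb C\setminus\tau$ that contains the finite set $S(f^m)$ and meets $\delta$. The component $V$ of $\mathbb C\setminus(Y\cup\delta)$ containing $\tau$ is simply connected, and it contains $\tau_{k_i-m}$ for large $i$. Each component of $f^{-m}(V)$ is mapped conformally onto $V$.

Every point of $\eta_j$ lies in such a component. That component meets, and therefore contains, $\eta_{i,j}$ for all large $i$. Consequently there is a single branch $h$ of $f^{-m}$ on $V$ with $\eta_{i,j}=h(\tau_{k_i-m})$ for large $i$, and $\eta_j=h(\tau)$. So $\eta_j$ is a tail.

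To find its address, take $w\in\tau$ of large modulus and points $w_i\in\tau_{k_i-m}$ with $w_i\to w$. By Proposition 1(c), the part of $\tau_{k_i-m}$ beyond $w_i$ has modulus at least $|w_i|^{1/K}$. Since $f,\dots,f^m$ are bounded on $D_{r_1}$, the $h$-image of this part lies in $J_{r_1}$ if $|w|$ and $i$ are large enough. Hence $h(w_i)\in J_{r_1}$ has address $\underline s^{k_i}$, and $h(w)$ has address $\underline s$. This proves the claim.

Tails are closed and omit $z_0$. By (11), the increasing union of the tails $\eta_j$ is therefore an open arc from $z_0$ to $\infty$. Any other tail with address $\underline s$ is nested with each $\eta_j$ and cannot contain them all, so it lies in this arc. ■

*Proof of Theorem 2.* Images and lifts of tails are tails, so $f^p$ maps $g_{\underline s}$ bijectively onto $g_{\sigma^p(\underline s)}$ for $\underline s\in\mathcal A$. Suppose that $\underline s,\underline s'\in\mathcal A$ have the same image under $\sigma^p$. Then $g_{\underline s}$ and $g_{\underline s'}$ are lifts of the same arc, and near their endpoint $z_0$ both are given by $\psi$. So they coincide, and $\underline s=\underline s'$. Thus $\sigma^p$ is a homeomorphism of the compact set $\mathcal A$.

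As in the polynomial case [M, §18], this forces $\mathcal A$ to be finite. Indeed, by uniform continuity of the inverse, there is $l$ such that the first $l$ entries of $\sigma^p(\underline s)$ determine the first $p$ entries of $\underline s\in\mathcal A$. Then, for every $j$, the first $l$ entries of $\sigma^{jp}(\underline s)$ determine the first $jp$ entries of $\underline s$. So $\#\mathcal A$ is at most the number of words of length $l$ in our finite alphabet.

Hence any $\underline s\in\mathcal A$ is fixed by $\sigma^{p'}$ for some multiple $p'$ of $p$. The map $f^{p'}$ is a homeomorphism of the open arc $g_{\underline s}$, under which all orbits tend to the end at $\infty$. We may therefore parametrize the arc so that $f^{p'}$ acts as $t\mapsto t+1$. It is then a periodic ray landing at $z_0$. ■

## 6. Explicit Families and Wakes

*Proof of Corollary 1.* By Theorems 1 and 2, we need only check the hypotheses of the latter. All functions in question have finite order.

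In the first case, $f(z)=L(e^z)$ for a nonconstant Laurent polynomial $L$. The critical values of $f$ are among those of $L$, and its local degrees are at most $\deg L$. Its only possible asymptotic values are $L(0)$ and $L(\infty)$, of which at most one is finite. Hypothesis 2 holds with $\beta=0$ because $f$ is periodic.

In the second case, $f$ has finitely many critical points, and $c$ is its only finite asymptotic value. For fixed $\rho$ and $\xi\to\infty$, the derivative of $Q+\log P$ on $D(\xi,\rho)$ is $(1+o(1))Q'(\xi)$, and $|Q'(\xi)|$ stays bounded away from zero. If $\rho$ was chosen large enough, then $Q+\log P$ takes two values differing by $2\pi i$ on this disk. So hypothesis 2 again holds with $\beta=0$. ■

For Corollary 2 we make explicit a reduction pointed out in [R1, Section 5]. Let $A_m$ be the union of the closures of the parameter rays of period dividing $m$. We use the following facts from [R1, Propositions 3, 4 and 6, Theorem 3, and the proof of Theorem 4].

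- $A_m$ is a locally finite disjoint union of single rays and pairs of rays, together with their parabolic landing points. Each pair bounds the wake of a hyperbolic component.
- Every hyperbolic component $W'\ne W$ in the wake of $W$ lies, together with its wake, in a subwake of $W$. The root of each subwake lies on $\partial W$.
- On a component of $\mathbb C\setminus A_m$, the fixed points of $E_\kappa^m$ continue analytically. If a dynamic ray of period dividing $m$ lands for one parameter in the component, then it lands throughout the component, at a holomorphically varying point.

*Proof of Corollary 2.* Suppose that $\kappa$ is a nonescaping parameter in the wake of $W$ that belongs neither to $\overline W$ nor to a subwake. Then $\kappa$ lies in the closure of no subwake, and hence in the closure of no hyperbolic component. So all cycles of $E_\kappa$ are repelling, and $\kappa\notin A_m$ for all $m$.

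A ray pair separating $\kappa$ from $W$ would lie inside the wake of $W$. It would then bound a wake contained in a subwake, and such a wake contains neither $\kappa$ nor $W$. So no pair separates them, and $\kappa$ and $W$ lie in the same component $U_m$ of $\mathbb C\setminus A_m$ for every $m$.

Let $n$ be the period of $W$, and continue a point of the attracting cycle to an analytic function $z:U_n\to\mathbb C$. By Corollary 1, a periodic dynamic ray of $E_\kappa$ lands at the repelling point $z(\kappa)$. Let $m$ be a common multiple of $n$ and the period of this ray. The ray lands throughout $U_m\subset U_n$, and its landing point equals $z$ by the implicit function theorem and the identity theorem. For parameters in $W$ it therefore lands at an attracting point, which is impossible. ■

Unlike Theorem 1, Theorem 2 is not proved here for all functions of finite type. Hypothesis 1 was used only in Proposition 2, where two unbounded orbits of asymptotic values might have no good radius in common. We do not know whether either hypothesis can be omitted.

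**Question.** Is there an entire function of finite order with finitely many singular values, none of them escaping, that has a repelling periodic point at which no periodic ray lands?
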